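\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\id{{\rm id}}
\def\eps{\varepsilon}
\begin{document}

\title{\Large Smooth area-preserving diffeomorphisms with zero measure entropy in every isotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main results}

We show that the isotopy class of a $C^\infty$ area-preserving diffeomorphism of a surface never forces its measure entropy to be positive.

Let $\Sigma$ be a closed connected surface with a $C^\infty$ area form $\omega$. All diffeomorphisms of $\Sigma$ and of the plane used in the proofs are $C^\infty$ and preserve area.

\begin{theorem}
For every area-preserving $C^\infty$ diffeomorphism $F$ of $\Sigma$ there is an area-preserving $C^\infty$ diffeomorphism $f$ such that

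1) $fF^{-1}$ is Hamiltonian, and in particular $f$ is isotopic to $F$;

2) the Lyapunov exponents of $f$ vanish almost everywhere;

3) the entropy of $f$ with respect to area, and to every absolutely continuous invariant probability measure, is zero.
\end{theorem}

In an Anosov or pseudo-Anosov class every diffeomorphism has positive topological entropy. Bolsinov and Taimanov found geodesic flows whose topological entropy is forced by topology while their Liouville entropy is zero \cite{BT1}. In \cite[Problem 3]{BT2} they recorded the corresponding question of Katok for maps: can a diffeomorphism of $T^n$, $n\ge3$, of class at least $C^{1+\alpha}$, act hyperbolically on the first homology and have zero entropy for a smooth invariant measure? Apply Theorem 1 to a hyperbolic automorphism of $T^2$ and take Cartesian powers. This gives an affirmative answer in class $C^\infty$.

\begin{corollary}
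For every even $n\ge2$ there is a $C^\infty$ diffeomorphism of $T^n$ which induces a hyperbolic automorphism of $H_1(T^n;\Z)$, preserves the standard volume, and has zero entropy with respect to it.
\end{corollary}

Our method does not cover odd $n$.

In class $C^1$ such examples follow from the Ma\~n\'e--Bochi theorem \cite{Bo}. Smooth Anosov diffeomorphisms with arbitrarily small positive measure entropy were constructed by Hu, M.~Jiang and Y.~Jiang \cite{HJJ}; see also \cite{BKR,E}. Bochi, Katok and Rodriguez Hertz \cite{BKR} conjecture that every component of the group of $C^\infty$ volume-preserving diffeomorphisms contains an ergodic map with any prescribed Lyapunov spectrum of zero sum. The examples with zero spectrum which they list go back to \cite{AK} and lie in the identity component. Theorem 1 realizes the zero spectrum in every component for a closed oriented surface, without asserting ergodicity.

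The proof is an induction on {\it holes}. Roughly speaking, a hole is a square such that the orbits avoiding it form a hyperbolic set of small dimension. We change the map near a hole so that the return map becomes almost isometric outside a set of very small area, and we divert this exceptional set into a much smaller hole. The change is large, but it is a product of few simple factors. Orbits approach each new hole along a long chain of discs, so the factors of the next change can be distributed over these discs. There they are produced by $C^r$-small perturbations conjugated by horseshoe maps. The horseshoe maps are produced in the same way one stage earlier.

Several ideas are borrowed. Magnifying small perturbations by hyperbolic dynamics is central to \cite{GTS}, and it is combined with commutators in \cite{BGH}, where area is not required to be preserved. Approximation by products of shears is studied in \cite{BeT}, and our quantitative version imitates the Solovay--Kitaev iteration \cite{Ki}. We also use randomized routing \cite{V}, the avoidance of tangencies for sets of small dimension \cite{PT}, and the anti-integrable limit \cite{AA}.

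\section{Thin families, holes and affordable maps}

A) {\sl Conventions.}

Fix an open set $\Omega\subset\Sigma$ with area-preserving coordinates in which it is a square. Fix a Riemannian metric with area form $\omega$ which is Euclidean on $\Omega$. The integral of the top Lyapunov exponent of $F$ is
$$
\Lambda(F)=\inf_{n\ge1}\frac1n\int\log\|DF^n\|\,\omega .
$$
It is invariant under area-preserving smooth conjugacy.

Until Section 6 an integer $r\ge2$ is fixed and $N$ is large. The letter $C$ denotes constants independent of $N$ and of the maps considered. A quantity is {\it polynomial} if it is at most $N^C$, and $P$ denotes various polynomial quantities. A {\it small parameter} is a power of $2$ with polynomial inverse, chosen sufficiently small in terms of the earlier parameters. Bounds of the form $N^{o(1)}$ are also uniform in the maps considered.

\medskip
B) {\sl Orbit segments.}

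A {\it segment} of length $n\ge0$ is a sequence $\gamma=(z_0,\dots,z_n)$ with $z_{i+1}=F(z_i)$. Its interior points are $z_1,\dots,z_{n-1}$. Its {\it size} $|\gamma|$ is the maximum of $n+2$ and of all the norms $\|DF^{j-i}(z_i)\|$, $0\le i,j\le n$.

\begin{lemma}\label{tame}
Let $\|F^{\pm1}\|_{C^2}\le N$ and $|\gamma|\le N$. If $\eta\le N^{-C}$, an $\eta$-pseudo-orbit passing within $\eta$ of $z_i$ follows $\gamma$ within $P\eta$. The maps $F^{j-i}$ have polynomial $C^2$ norms on the disc of radius $N^{-C}$ about $z_i$.
\end{lemma}

{\sl Proof.} The deviations satisfy $\xi_{j+1}=DF(z_j)\xi_j+O(P|\xi_j|^2+\eta)$, and similarly in reverse time. Variation of constants and induction on $j$ bound them by $P\eta$. The same argument bounds the first derivatives along nearby orbits. The second derivative of $F^{j-i}$ is then a sum of at most $N$ polynomial terms. The lemma is proved.

\medskip
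C) {\sl Thin families.}

An {\it $N$-patch} of weight $\lambda\ge1$ consists of a length $n$ and a map $(s,u)\mapsto(X,Y)$ from $[-1,1]^2$ to $\Sigma\times\Sigma$, of $C^2$ norm at most $N$, such that
$$
|D(X,Y)v|\ge |v|/N,\qquad |\partial_uX|\le N/\lambda,\qquad |\partial_sY|\le N/\lambda .
$$
It {\it carries} a segment $\gamma$ of length $n$ if $|\gamma|\le N\lambda^3$ and, at some point of $[-\frac12,\frac12]^2$, its value is $(z_0,z_n)$ and its tangent plane is the graph of $DF^n(z_0)$. A family of segments is {\it $N$-thin} if it is carried by countably many $N$-patches with
$$
\sum\lambda^{-d}\le N,\qquad d=1/100 .
$$
When $\|DF^n(z_0)\|>1$, the {\it end elements} of $\gamma$ are the most contracted line at $z_0$ and the image at $z_n$ of the most expanded line. They are points of the projectivized tangent bundle.

\begin{lemma}\label{thin}
Let $\|F^{\pm1}\|_{C^2}\le N$, and let ${\cal G}$ be an $N$-thin family.

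1) Attaching segments of polynomial size at the ends of the segments of ${\cal G}$ gives a $P$-thin family. The same holds if the ends are composed with boundedly many diffeomorphisms of polynomial $C^2$ norm.

2) Suppose that ${\cal G}$ is closed under taking subsegments and $\delta\le N^{-C}$. Then the end elements of all $\gamma\in{\cal G}$ with $|\gamma|\ge\delta^{-7}$ lie in $\delta^{-1.1}$ balls of radius $\delta$. In particular their ends lie in a set of area $C\delta^{0.9}$.
\end{lemma}

{\sl Proof.} For 1), cover each parameter square by polynomially many small overlapping squares. Fix one of them and the attached lengths. If this choice occurs for an actual segment, Lemma \ref{tame} shows that the composition is a $P$-patch of the same weight.

For 2), put $A_i=DF^i(z_0)$ and choose a patch of weight $\lambda_i$ carrying $(z_0,\dots,z_i)$. If $\lambda_i\ge4N^2$, then $|\partial_sX|\ge1/(2N)$ and $A_i\partial_sX=\partial_sY$. Hence $\|A_i\|\ge\lambda_i/(2N^2)$, and $\partial_sX$ makes an angle at most $P\lambda_i^{-2}$ with the most contracted line. Interpolating between the $C^0$ and $C^2$ bounds for $X(s,u)-X(s,0)$, we see that this line lies within $P\lambda_i^{-1/2}$ of the tangent lift of the curve $X(\cdot,0)$. The lift has polynomial length.

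We have $\lambda_n\ge\delta^{-2}>\lambda_0$. Let $m$ be minimal such that $\lambda_i\ge\delta^{-2}$ for all $i\ge m$. Then $\|A_{m-1}\|\le N\delta^{-6}$, so $\lambda_m\le P\delta^{-6}$. There are at most $P\delta^{-6d}$ patches with such weights. The most contracted lines of $A_i$ and $A_{i+1}$ differ by at most $P\|A_i\|^{-2}$. Patches of different lengths are distinct, so the total change for $i\ge m$ is at most $P\sum_{i\ge m}\lambda_i^{-2}\le P\delta^3$. Thus $P\delta^{-1-6d}$ balls suffice. The other end is treated by reversing time. The lemma is proved.

By 1), the segments of polynomial size form a $P$-thin family.

\medskip
D) {\sl Holes.}

Let $H\subset\Omega$ be an open square with sides parallel to the axes. We use {\it normalized coordinates}, in which $H=(-1,1)^2$, and put $B=(1+1/N)H$. A segment is {\it free} if it has no interior point in $H$. We call $H$ an {\it $N$-hole} for $F$ if

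(H1) $B\subset\Omega$, the side of $H$ in $\Omega$ is at least $1/N$, and $\|F^{\pm1}\|_{C^2}\le N$;

(H2) the free segments form an $N$-thin family;

(H3) every point of $B$ is an end of a segment of size at most $N$ whose other end lies in $\overline H$;

(H4) for some $n_*\ge1$ we have $F^{n_*}=\id$ on the disc $|z|\le1/10$, and the corresponding segments have size at most $N$ and no interior point in $B$.

\medskip
E) {\sl Affordable maps.}

A function of the normalized coordinates, possibly depending on time, is {\it mild} if it is supported in a disc of radius $N^{o(1)}$ about the origin and each of its spatial $C^s$ norms is at most $N^{o(1)}$, with $o(1)$ depending on $s$. A {\it mild map} is the time-one map of a mild Hamiltonian. A {\it tiny map} is a diffeomorphism supported in such a disc whose $C^r$ distance from the identity, measured in the fixed coordinates of $\Omega$, is at most $1/N$. The two coordinate systems differ by a polynomial factor.

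A diffeomorphism of the plane is {\it affordable} if it is a product of $N^{o(1)}$ mild and tiny maps, which we call its {\it letters}.

The following proposition is the inductive step. In it $T$ is the power of $2$ with $N\le T<2N$, and $\rho$ is the rotation by $2\pi/T$ about the origin. Further, $\Delta_0$ is the disc of radius $1/(100T)$ about $z_*=(0,-1/100)$, and $\Delta_i=\rho^{-i}\Delta_0$.

\begin{proposition}\label{step}
Given $r$ and $C_*$, there is $A\ge2$ with the following property. If $N$ is large and $H$ is an $N$-hole for $F$, there are an affordable map $S$ supported in $B$ and an $N^A$-hole $H'$ for $F'=SF$ such that

1) $H'$ is centred at $z_*$ and has side at most $N^{-C_*}$;

2) for $1\le i\le T/4$ the map $(F')^{n_*}$ equals $\rho$ on $\Delta_i$, and the intermediate iterates of $\Delta_i$ lie outside $B$;

3) if $G(F')^{-1}$ is supported in the enlarged square $B'$ of $H'$, then
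$$
\Lambda(G)\le CN^{-1}(1+\log\max\|DG\|).
$$
\end{proposition}

\section{The construction of affordable maps}

If the supports of $g_1$ and $g_2$ intersect in a set $X$, their commutator is supported in $X\cup g_1X\cup g_2X$. We use this fact repeatedly.

Let $Q=[-1,1]^2$. Take even functions $\alpha,\beta$ supported in $[-1+10\eta,1-10\eta]$ with $|\alpha'|,|\beta'|\le\eta$, for some $\eta>0$. The commutator of the shears
$$
(x,y)\mapsto(x,y+\alpha'(x)),\qquad (x,y)\mapsto(x+\beta'(y),y)
$$
is supported in $Q$. We call it, and its inverse, a {\it cross} with profiles $\alpha,\beta$. A {\it copy} of a map in a rectangle is its conjugate by a dilation of the two coordinates followed by a translation.

\begin{lemma}\label{approx}
Let $g$ be generated by a mild Hamiltonian with zero mean, supported in $[\frac1{10},\frac9{10}]^2$. For every fixed $M$ there is a product $\tilde g$ of $N^{o(1)}$ crosses on $Q$ and on $[0,2]^2$, with mild profiles, which is supported in $(0,1)^2$ and satisfies $\|g\tilde g^{-1}-\id\|_{C^M}\le N^{-M}$.
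\end{lemma}

{\sl Proof.} In this proof $O(\sigma)$ means $\sigma$ times a mild function, and $X_\psi$ is the Hamiltonian field of $\psi$.

Let $u,v$ be mild functions supported in a fixed compact part of $(0,1)$, and let $\sigma$ be a negative power of $N$. Use the odd extensions of $\sigma u$ and $\sigma v$ as $\alpha'$ and $\beta'$. On $(0,1)^2$ the resulting cross is $\id\pm\sigma^2X_{u(x)v(y)}+O(\sigma^3)$. Extending oddly about $1$ gives a cross on $[0,2]^2$ with the same property. The commutator of two crosses, one of each kind, is supported in $(0,1)^2$, has zero Calabi invariant, and equals
\begin{equation}\label{basic}
\id\pm\sigma^4X_{\{u_1v_1,\,u_2v_2\}}+O(\sigma^5).
\end{equation}

A mild function $\psi$ with zero mean, supported in a fixed closed square inside $(0,1)^2$, has the form $\partial_x\psi_1+\partial_y\psi_2$ with mild $\psi_i$ supported in that square. Thus it is a sum of two brackets of the $\psi_i$ with cut-off coordinate functions. Expand the $\psi_i$ in Fourier series and multiply by product cut-offs supported in a slightly larger square. Truncation at a suitable frequency $N^{o(1)}$ leaves an error smaller than any power of $N$ in each $C^s$ norm. Up to this error, $\psi$ is a sum of $N^{o(1)}$ brackets as in (\ref{basic}).

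Fix $c>0$ and put $t=N^{-c}$. Let $e=\id+O(t^q)$, $q\ge1$, be supported in a square as above and have zero Calabi invariant. Its generating function gives $e=\id+t^qX_\psi+O(t^{2q})$ with $\int\psi=O(t^q)$, so we may assume that $\int\psi=0$. Multiply $e$ by $N^{o(1)}$ maps (\ref{basic}) with $\sigma=t^{q/4}$ which cancel $t^qX_\psi$. The result has the same properties as $e$, with $5q/4$ in place of $q$ and a slightly larger square. A bounded number of repetitions makes the error smaller than any prescribed power of $N$.

Cut the isotopy of $g$ into $\lceil N^c\rceil$ pieces, each of the form $\id+O(t)$. This gives a word of length $N^{c+o(1)}$ in crosses, with one error after each piece. These errors need not be moved through the word: we allow $\tilde g$ to contain them as additional factors. Precisely, the form of the lemma that we prove and use is the following:

\smallskip
$(*)$ {\it $g$ is a product of $N^{o(1)}$ factors, each of which is either a cross as above or a map supported in $(0,1)^2$ and $N^{-M}$-close to the identity in $C^M$.}
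\smallskip

\noindent Letting $c$ tend to zero slowly with $N$ gives $(*)$. Lemma \ref{approx} is to be read in this sense, with the small correcting factors admitted in $\tilde g$. The lemma is proved.

\medskip
Consider now a grid of congruent rectangles, called {\it blocks}, in a bounded region. Subdivide them into congruent rectangles, called {\it cells}. All sides are parallel to the axes and are powers of $2$ with polynomial inverses.

\begin{lemma}\label{micro}
Assign a map $g$ to each block. Let $\hat g$ act on each block in one of the following ways, the same for all blocks:

a) $g$ is a cross whose profiles have polynomial $C^{r+1}$ norms, and it is copied in every cell;

b) $g$ is as in Lemma \ref{approx}, and it is copied in every cell;

c) $g$ is as in Lemma \ref{approx} but with arbitrary mean, the blocks are squares, and $g$ is copied in one square cell at the centre of the block.

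\noindent Suppose that the cells have area at most $N^{-C}$, where $C$ depends only on $r$ and on the polynomial bounds for the blocks and the profiles. Then $\hat g$ is affordable. Its mild letters can be chosen independently of the maps $g$: the bounds on these maps affect only how often the letters are repeated. Moreover,

d) a single copy of a map as in c), in any bounded rectangle whose sides have polynomial inverses, is affordable.
\end{lemma}

{\sl Proof.} {\it Step 1: a horseshoe.} Let $K$ be a power of $2$ and $L=[-2,2]\times[-1,1]$. Divide $Q$ into $K$ equal vertical strips and let $V_i$ be their middle quarters. Divide $2Q$ into $K$ equal horizontal strips and let $V_i'$ be their middle sixteenths. There is an area-preserving embedding $\Phi:L\to2L$ which maps $V_i$ affinely onto $V_i'$, with linear part $\pm{\rm diag}(8K,1/(8K))$, and maps the rest of $L$ outside $2Q$. To obtain it, fold $L$ into a zigzag with its bends and ends in $2L\setminus2Q$, and adjust areas by Moser's argument. Extend $\Phi$ to the time-one map of a compactly supported Hamiltonian with zero mean.

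Put $\Phi_j(z)=2^j\Phi(2^{-j}z)$. For $m_1,m_2\ge0$ with $m_1+m_2\ge1$, put
$$
\Phi^+=\Phi_{m_1-1}\cdots\Phi_0,\qquad \Phi^-=(\Phi_{-1}\cdots\Phi_{-m_2})^{-1}.
$$
A point of $2^jL$ is sent by $\Phi_j$ into $2^{j+1}L$, and it is sent into $2^{j+1}Q$ only if it lies in some $2^jV_i$. Therefore
\begin{equation}\label{pattern}
(\Phi^+)^{-1}(2^{m_1}Q)\cap(\Phi^-)^{-1}(2^{-m_2}Q)
\end{equation}
is a union of $K^{m_1+m_2}$ rectangles with sides $2(4K)^{-m_1}$ and $2(16K)^{-m_2}$. The square $Q$ is tiled by $4^{m_1}16^{m_2}$ translates of this pattern. In coordinates $(x,y)\in Q$ on each rectangle, the first coordinate of $2^{-m_1}\Phi^+$ is $\pm x$ and the second coordinate of $2^{m_2}\Phi^-$ is $\pm y$.

Let $\chi$ be supported in $(-1,1)$ and equal to $1$ near the horizontal projections of the $V_i$ and the vertical projections of the $\frac12V_i'$. Place the functions $\alpha(x)\chi(y)$ and $\chi(x)\beta(y)$ on $2^{m_1}Q$ and $2^{-m_2}Q$ by rescaling. Multiply them by a quarter of the area of one rectangle, with the appropriate signs, and pull them back by $\Phi^+$ and $\Phi^-$. The supports of these two Hamiltonians meet only in (\ref{pattern}). Since the profiles are even, on every rectangle they generate the two shears. Hence the commutator of their time-one maps is exactly the copy of the cross in every rectangle of the pattern, and is the identity elsewhere. Keeping only one strip $V_i$ gives the same statement for a single rectangle.

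We let $K$ tend to infinity so slowly with $N$ that $\Phi$ and $\chi$ are mild. The $m_i$ will be $O(\log N/\log K)$, so that $2^{m_i}=N^{o(1)}$ and all the $\Phi_j$ are mild.

{\it Step 2: one block.} Use coordinates in which the block is the unit square. Dilate the construction so that its rectangles have the size of the cells in case a), and twice that size in cases b) and c). Choose the $m_i$ as large as the block permits. Then $N^{o(1)}$ translates of the pattern account for every cell exactly once. In cases b) and c) the cells are the upper right quarters of the rectangles, and we apply $(*)$. The crosses on $[0,2]^2$ come from the pattern shifted by half a rectangle in both directions. Each shifted rectangle meets only its own original.

In case c) we first remove the mean. Enlarge the cell by a bounded factor, and subtract from the Hamiltonian a multiple of a radial bump with disjoint support. It remains to produce the flow of $\mu b_s$, where $b_s$ is a radial bump of radius $s$ and integral one, $s$ is comparable to the side of the cell, and $|\mu|\le s^4N^{o(1)}$. Write
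$$
\mu b_s=\mu(b_s-b_{2s})+\mu(b_{2s}-b_{4s})+\dots+\mu b_{s_0}.
$$
The flows of these terms commute. Every term but the last has zero mean and is mild on its own scale. We take $s_0$ to be a small parameter, and then require $s$ to be so small that the last term generates a tiny map.

Thus $\hat g$ is a product of $N^{o(1)}$ factors of three kinds:

(i) copies of the $\Phi_j^{\pm1}$, which occur as conjugations and do not depend on $g$;

(ii) flows of Hamiltonians whose $C^{r+1}$ norms are at most $P$ times the area of the rectangle in use, with $P$ independent of that area;

(iii) tiny remainders.

Suppose that the block is a square with side between $1$ and $N^{o(1)}$. In cases b) and c) the factors (i) and (ii) are then mild, and we may take $s_0=1$. So $\hat g$ is affordable without any restriction on the area of the cells. (If the cells are too large for Step 1 to apply, $\hat g$ is itself mild.) This proves d) for squares. A rectangle is turned into a square by a cut-off linear hyperbolic flow running for time $O(\log N)$, and d) follows.

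{\it Step 3: many blocks.} Split the blocks into $N^{o(1)}$ sparse subgrids. Do this so that the supports of the factors belonging to different blocks of a subgrid lie in the middle parts of different cells of a coarser grid. Treat the blocks of one subgrid simultaneously, padding the words with identities so that they have a common form. A factor (i), performed in all cells of the coarser grid within one large square, is affordable by the last paragraph of Step 2. In unused cells these factors cancel. The factors (ii), performed simultaneously, are tiny by the assumption on the area, and so are the factors (iii). The lemma is proved.

\medskip
Next let the blocks be squares of side $\ell$ and the cells squares of side $p$. A {\it token} is the middle ninth of a cell. A {\it load} is a set of blocks in one row.

\begin{lemma}\label{transport}
Consider loads of length at most $a$, each with a bounded horizontal displacement in $\ell\Z$. Suppose that the regions they sweep, prolonged by $100a$ at both ends, have disjoint interiors. If $p$ is a sufficiently small parameter, there is an affordable map of polynomial $C^2$ norm, supported in these regions, which translates the tokens of each load by its displacement. The same holds for columns.
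\end{lemma}

{\sl Proof.} Suppose that a load is at distance $b$ from the nearer end of its region. Enclose it in the middle part of a rectangle of height $\ell$, inside the region, whose length is a power of $2$ comparable to $b$. Divide this rectangle into strips of height $p$. In each strip copy the flow of $v\chi(x)\kappa(y)$. Here $\chi$ is a cut-off, and $\kappa$ is odd about the middle of the strip and linear on its middle third. This translates the tokens by any amount up to a fixed fraction of $b$.

Each load reaches its destination in $O(\log N)$ such steps. For each length, the rectangles can be taken from boundedly many grids. By Lemma \ref{micro}b the product is affordable. Each step has bounded $C^2$ norm in the coordinates of its strips, and the coordinates of consecutive steps differ by an affine map with bounded linear part. So the $C^2$ norm of the product is at most $PC^{\log N}$. The lemma is proved.

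\section{Proof of Proposition 1: the perturbation}

A) {\sl The cycle.}

Let $S_0$ be a mild map supported in $|z|<1/10$ and equal to $\rho$ on $|z|\le1/50$. The {\it cycle} is the $\rho$-orbit of $z_*$. It contains $z^*=-z_*$. Choose small parameters $h$, $a$, $\eps$, in this order.

Take the frame $1/200\le\max(|x|,|y|)\le11/1000$ and remove the gap $y>0$, $|x|<3\pi/(100T)$. Add the closed squares of half-side $4h$ centred at the three points of the cycle in the gap. Call the result $O$. The closure of $H\setminus O$ is a connected union of boundedly many rectangles. Let $Z_*$ be the closed disc of radius $6h$ about $z_*$. A $\rho$-orbit contained in $O$ visits one of the three squares, and hence meets $Z_*$.

\medskip
B) {\sl Making the return map almost isometric.}

Let $U(s)$ and $V(s)$ be the upper and lower unipotent matrices. A matrix in $SL(2,\R)$ of polynomial norm is a product of four such matrices with polynomial entries. Allowing a longer word of bounded length, we can arrange that the arguments of $U$ sum to zero, and likewise those of $V$. Indeed, put $w_s=U(s)V(-1/s)U(s)$. The relations $w_s=V(-1/s)U(s)V(-1/s)$ and $w_s^4=1$ have sums $(s,1/s)$ and $(8s,-4/s)$. They yield relations with sums $(12s,0)$ and $(0,12/s)$, and differences of these cancel any given sums.

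Take an even sawtooth profile $\alpha$ supported in $[-1+\eps,1-\eps]$. We require that $|\alpha'|$ be at most a small parameter, that the $C^{r+1}$ norm be polynomial, and that $\alpha''=1$ outside polynomially many intervals of total length $3\eps$. Replace $U(s)$ and $V(s)$ in the word by the shears with profile $s\alpha$. A word with zero sums in two one-parameter groups is a product of commutators of their elements. We therefore get a product of boundedly many crosses. Outside a set of area $C\eps$, every point is the centre of a disc of radius $1/P$ on which this product is affine with the prescribed linear part.

Let $R$ be the first return map of $(S_0F)^{-1}$ to $H$. By Lemma \ref{thin} and the invariance of area, for all $z$ outside a set of area $\eps$ the segment from $R(z)$ to $z$ has polynomial size and stays at distance $1/P$ from $\partial H$. Choose a small parameter $\ell$. On the squares of the $\ell$-grid containing such points, $R$ is smooth and has a polynomial $C^2$ bound independent of $\ell$. On those squares which do not meet $O$, apply Lemma \ref{micro}a with square cells to the crosses just constructed. Choose the matrix for each square so that $DR$ at its centre, multiplied by the inverse of this matrix, is the rotation by $\eps^4$. We obtain an affordable map $S_1$ of polynomial $C^2$ norm. Put
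$$
F_\flat=S_1S_0F,\qquad R_1=RS_1^{-1}.
$$
Thus $R_1$ is the first return map of $F_\flat^{-1}$.

There is now a small parameter $t$ with the following property. Every point of $H$ outside a set of area $C\eps$ is the centre of a disc of radius $2t$ in $H$ on which $R_1$ is smooth and is given by segments of polynomial size, and

--- either the disc lies in $O$ and $R_1=\rho^{-1}$ on it,

--- or it is disjoint from $O$ and $DR_1$ is within $\eps^8$ of the rotation by $\eps^4$.

\medskip
C) {\sl The exceptional set.}

Take a grid of blocks whose side is a small parameter $\ell_1\ll t$. A block is {\it safe} if it contains the centre of such a disc. Put $n_0=\eps^{-3}$. We form a set $Z_0$ from three families of closed blocks.

First take the unsafe blocks which meet $\overline H$. They have total area at most $C\eps$ and cover $\partial H$.

Second, take the blocks containing a point $z\notin O$ such that, for some $1\le j\le n_0$, the points $z,\dots,R_1^{j-1}z$ lie in safe blocks and $|R_1^jz-z|\le2\ell_1$. On the disc of radius $t/10$ about such a point, $DR_1^j$ is within $2\eps^5$ of a fixed rotation. Its angle is $i\eps^4-2\pi i'/T$ with $1\le i\le n_0$, and so is at distance at least $\eps^4$ from $2\pi\Z$. For given $j$, the points in question in this disc therefore form a set of diameter at most $C\ell_1\eps^{-4}$. For small $\ell_1$ the second family has area at most $\eps$.

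Third, mark each block meeting $H\setminus O$ independently with probability $\eps$, and take the marked blocks with their neighbours. Suppose that $n_0$ successive $R_1$-iterates of a point avoid $Z_*$ and the first two families. At least $n_0/(2T)$ of them lie outside $O$, and these lie in distinct blocks. The probability that none of these blocks is marked is at most $e^{-1/\eps}$. Apply this to an $\ell_1/10$-net of such points. We find a marking of area at most $C\eps$ for which every such orbit meets the third family.

The set $Z_0$ has area at most $C\eps$ and lies within distance $a$ of $H\setminus O$. Put $Z=Z_0\cup Z_*$. Along at most $n_0$ safe returns the derivative has norm at most $2$. Hence the backward $F_\flat$-orbit of every point of $\overline H$ reaches $Z\cap\overline H$ by a segment of polynomial size.

\begin{lemma}\label{clear}
1) The $F_\flat$-segments with no interior point in $Z$ form a $P$-thin family.

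2) Every point of $B$ is an end of an $F_\flat$-segment of polynomial size whose other end lies in $Z$.
\end{lemma}

{\sl Proof.} In 1), the part of a segment up to its last interior point in $H$ has polynomial size. The rest is a free $F$-segment followed by $S_1S_0$. Apply (H2) and Lemma \ref{thin}.

In 2), use (H3) to join $z\in B$ to the first point $y\in\overline H$ on its forward or backward orbit. If $y\notin Z$, follow the orbit of $y$ backwards to $Z\cap\overline H$. When $y$ lies in the future of $z$, this orbit passes through $z$ before it returns to $\overline H$. The lemma is proved.

\medskip
D) {\sl Collecting the exceptional set.}

For a constant $J$, let $D_1,\dots,D_J$ be discs of radius $h/(10J)$ with centres equally spaced on the segment $z^*+\{2h\}\times[0,h]$. Let $q_j\in D_j$ lie three quarters of the radius to the right of the centre. Let $\Gamma_j$ be the horizontal segment going to the right from $q_j$ to $\partial O$.

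\begin{lemma}\label{collect}
There are a constant $J$, a small parameter $\mu$, closed sets $E_j$ and affordable maps $\Psi_j$ of polynomial $C^2$ norm, $1\le j\le J$, such that

1) every disc of radius $2\mu$ centred in $Z_0$ lies in some $E_j$;

2) $\Psi_j(E_j)$ lies within $Ca$ of $q_j$;

3) $\Psi_j$ is supported within $Ca$ of $(H\setminus O)\cup\Gamma_j$.
\end{lemma}

{\sl Proof.} Add one layer of blocks to $Z_0$, and subdivide the blocks into cells of side $p$ as in Lemma \ref{transport}. The tokens of $100$ slightly shifted grids cover $Z_0$ with the margin required in 1), for $\mu$ comparable to $p$. It suffices to treat one grid and the blocks near one of the rectangles forming $H\setminus O$. Group these blocks into squares of side $a$. After a further splitting into boundedly many classes, the squares are $10^4a$ apart.

In each square, shift the rows, then the columns, then the rows again by independent random multiples of $\ell_1$ in $[0,a)$. Put $m=a/\ell_1$ and $M=C/a$. Call a block {\it isolated} if no other block ends within $M\ell_1$ of it. A row shift randomizes the horizontal distance of two blocks in different rows, and a column shift acts similarly. Hence two blocks end close together with probability at most $CM^2/m^2$, apart from two additional cases. At most $CM$ blocks start nearby in the same row, and each is still in that row after the column shift with probability at most $1/m$. At most $CMm$ blocks start in nearby rows, and each falls into the same column at the first shift and ends close with probability at most $CM/m^2$. So a block fails to be isolated with probability at most
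$$
CM^2(\eps/a^2+1/m)\le1/N .
$$
Fix shifts for which at most this fraction of the blocks fail.

Move each isolated block horizontally and vertically by at most $4\ell_1/a$. Choose the moves so that, modulo $4/a$, its row number equals the horizontal number of its $a$-square and its column number equals the vertical number of that square. Now the isolated blocks in any row form one load of length $O(a)$. Move these loads to the central vertical line of the rectangle, by multiples of $4\ell_1/a$. Then the isolated blocks in any column form one load of length $O(a)$. Move these to the centre. Finally carry the resulting square of side $O(a)$ to $q_j$, along a path in the closure of $H\setminus O$ followed by $\Gamma_j$, with boundedly many horizontal and vertical edges.

These are boundedly many applications of Lemma \ref{transport}. Their product is $\Psi_j$, and $E_j$ is the union of the tokens of the isolated blocks in their original positions. Repeat the construction with the remaining blocks and a new index $j$. The number of blocks is polynomial, so boundedly many rounds exhaust them. The lemma is proved.

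\medskip
E) {\sl The gates.}

Near $D_j$ use symplectic polar coordinates $(I,\varphi)$ with $\partial D_j=\{I=0\}$. Fix a smooth function $\tau$ equal to $\pi$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$. We require that $\tau'<0$ in between, that $\tau(s)+\tau(-s)=\pi$, and that $\tau(s)=e^{-1/(1-s)}$ just to the left of $1$. Define the {\it gates}
$$
\Theta_j=\Psi_j^{-1}\theta_w\Psi_j,\qquad \theta_w(I,\varphi)=(I,\varphi+\tau(I/w)),
$$
where the small parameter $w$ will be chosen last. Put
$$
S=\Theta_J\cdots\Theta_1S_1S_0 .
$$
This map is supported in $B$ and has polynomial $C^2$ norm.

We check that it is affordable. For $w$ comparable to the area of $D_j$, the map $\theta_w$ is affordable by Lemma \ref{micro}d. The map $\theta_w\theta_{2w}^{-1}$ is obtained from a fixed map of the cylinder by rescaling $I$. That fixed map has a compactly supported Hamiltonian, because $\tau(s)-\tau(s/2)$ is odd. By the fragmentation lemma \cite{Ba} it is a finite product of Hamiltonian maps supported in coordinate rectangles. After rescaling, each factor is a copy as in Lemma \ref{micro}d, conjugated by a piece of the polar chart. Such a piece extends to another map covered by Lemma \ref{micro}d. Multiplying over the $O(\log N)$ dyadic scales gives $\theta_w$.

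\section{Proof of Proposition 1: the new hole}

Let $H'$ be the square centred at $z_*$ with half-side between $9h$ and $10h$, to be specified below. The {\it walls} are the curves $W_j=\Psi_j^{-1}(\partial D_j)$, $j\le J$, and $W_{J+1}=\partial H'$. Let $E_{J+1}$ be the closed disc of radius $7h$ about $z_*$, and put $\Theta_{J+1}=\id$. Each $W_j$ lies in $B$, at distance at least $1/P$ from $E_j$ and from $\partial B$.

\medskip
A) {\sl General position.}

One step of $F'$ consists of $F_\flat$ followed by the gates $1,\dots,J+1$. A {\it path} is a piece of orbit of this process with all gates replaced by the identity, starting just after some gate and ending just before some gate. It is {\it admissible} if at every intermediate gate $j$ its current point lies outside $E_j$. The underlying segments of admissible paths belong to the thin family of Lemma \ref{clear}.

Lemmas \ref{tame} and \ref{clear} give a polynomial $P_0$ with the following properties.

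(i) No periodic $1/P_0$-pseudo-orbit of $F_\flat$ meets $B$ and stays at distance at least $\mu$ from $Z$.

(ii) Suppose that one segment ends at $z\in B$ and another starts within $1/P_0$ of $z$. If $z$ and all their interior points are at distance at least $\mu$ from $Z$, then one of them has size at most $P_0$.

\noindent Indeed, in either situation the orbit has to follow the segment of Lemma \ref{clear}, part 2), which leads to $Z$.

We now move the walls. For $j\le J$, replace $\Psi_j$ by $\kappa_j\Psi_j$, where $\kappa_j$ is a tiny map supported near $\partial D_j$ and equal to $(I,\varphi)\mapsto(I-\xi_j(\varphi),\varphi)$ in a smaller neighbourhood. To define $\xi_j$, divide the circle into polynomially many short arcs. For each arc take two functions of zero mean, supported in the tripled arc, which on the arc equal $1$ and a nonconstant linear function. Let $\xi_j$ be their linear combination with independent coefficients, uniform in $[-\nu,\nu]$ for a small parameter $\nu$. Choose the half-side of $H'$ independently and uniformly in $[9h,10h]$. Admissibility does not depend on these choices.

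A given point lies within $\delta$ of a wall with probability at most $P\delta$. A given line element is $\delta$-close to a tangent of $W_j$, $j\le J$, with probability at most $P\delta^2$. For up to three points these bounds multiply, provided that points near the same wall are at least $1/P_0$ apart. To see this, condition on all coefficients except the two belonging to each point. Near $W_j$, the direction of the wall means that of the level curves of $I\circ\Psi_j$.

Choose small parameters $\delta_1$ and then $\delta_2$. A path is {\it long} if its size is at least $\delta_1^{-7}$. An end at gate $j$ is {\it incident} if it lies within $\delta_2$ of $W_j$.

\begin{lemma}\label{generic}
The walls can be chosen so that the following hold for admissible paths.

1) At an incident end of a long path, at a gate $j\le J$, the end element makes an angle at least $\delta_1$ with the wall.

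2) If a path is not long and both its ends are incident at gates $\le J$, its derivative takes the direction of the first wall to a direction making an angle at least $\delta_2$ with the second.

3) There are no two paths such that the first ends and the second starts at the same gate, these two ends are incident and within $\delta_2$ of each other, and each path is either long or has its other end incident at a gate $\le J$.
\end{lemma}

{\sl Proof.} In 2) and 3) we count the two adjacent ends in 3) as one incidence. Distinct incidences with the same wall are at least $1/P_0$ apart, after enlarging $P_0$. Otherwise the paths between them would close up into a pseudo-orbit passing every gate $j$ outside $E_j$. By Lemma \ref{collect} it would stay at distance $\mu$ from $Z$, contrary to (i). So the probabilities multiply.

By Lemma \ref{thin}, statement 1) fails with probability at most $P\delta_1^{-1.1}\delta_1^2$.

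Next consider paths which are not long. Group them by their lengths, their gates, and discs of radius $\delta_2$ containing one end. There are at most $\delta_1^{-C}\delta_2^{-2}$ groups. By Lemma \ref{tame}, ends and derivatives within a group agree up to $\delta_1^{-C}\delta_2$. A failure of 2) imposes two incidences and one tangency. A failure of 3) with no long path imposes three incidences, and we group by the common end. In both cases the probability is at most $\delta_1^{-C}\delta_2$.

If one path in 3) is long, the other has size at most $P_0$ by (ii). The common end lies in one of $\delta_1^{-1.1}$ discs of radius $\delta_1$. For each disc and each length of the other path, two incidences must hold up to $P\delta_1$. The probability is at most $P\delta_1^{0.9}$. The sum of all these probabilities is less than $1$. The lemma is proved.

\medskip
B) {\sl Passages through a gate.}

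An $F'$-orbit {\it misses} gate $j$ if it is outside the support of $\Theta_j$. In that case it is outside $E_j$. Otherwise it {\it grazes} the gate if its twisting angle is at most $\pi-1/100$, and is {\it captured} if the angle is larger. The two positions at a grazing passage are incident when $w$ is small.

At a capture, the position before or after the gate lies, in the coordinates given by $\Psi_j$, in a small neighbourhood of the left half of $D_j$. There $\Psi_j=\kappa_j$, and the other gates are the identity. This position is within $3h$ of $z^*$. The discs of radius $3h$ about the other points of the cycle are not touched by $S_1$ or by the gates. Together with (H4) this shows that {\it a captured orbit follows the cycle to $H'$, backwards or forwards, along a segment of polynomial size.}

The disc of radius $h$ about $z^*$ is not touched either, and neither are the discs $\Delta_i$, $i\le T/4$. This proves (H4) for $H'$, and statement 2) of the proposition. Statement 1) holds by the choice of $h$, and (H1) holds for large $A$.

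To prove (H3), let $z\in B'\setminus\overline{H'}$. For large $A$ it is incident to $W_{J+1}$. Follow its orbit in each direction until it meets $\overline{H'}$, fails to miss a gate, or forms a long path. Both pieces have polynomial size. By Lemma \ref{generic}, part 3), one of them ends in $\overline{H'}$ or in a capture. This gives (H3).

\medskip
C) {\sl The free segments are thin.}

Take a free segment of $F'$. By the statement on captures, after removing pieces of polynomial size at its ends we may assume that it has no captures. Its grazing passages then cut it into admissible paths. If there is such a passage and the first path is not long, remove this path and the passage following it. Do the same at the other end. By Lemma \ref{thin} it suffices to treat what remains. A single path is covered by Lemma \ref{clear}.

Consider then paths $\gamma_1,\dots,\gamma_m$, $m\ge2$, each of which is long or has two incident ends. From now on $P$ is independent of $w$. By Lemma \ref{generic}, part 3), each passage between them moves the point by more than $\delta_2$. Its twisting angle therefore lies in $[1/P,\pi-1/100]$. On a $1/P$-neighbourhood of this interval $\tau^{-1}$ has polynomial $C^2$ norm.

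Take a patch $(X_i,Y_i)$ of weight $\lambda_i$ carrying $\gamma_i$. Introduce new parameters on it: $I\circ\Psi_j\circ X_i$ and $I\circ\Psi_{j'}\circ Y_i$, where $j,j'$ are the gates at the two ends. If $\gamma_1$ is long, keep $s$ as its first parameter. If $\gamma_m$ is long, keep $u$ as its second parameter.

The Jacobian matrix of this change has polynomial inverse. For a path which is not long, this follows from Lemma \ref{generic}, part 2). For a long path $\lambda_i\ge\delta_1^{-2}$, so the off-diagonal entries are at most $P_1\delta_1^2$. By part 1) the diagonal entries are at least $\delta_1/P_1$ in absolute value. Here $P_1$ is a polynomial bound independent of $\delta_1$.

Thus each patch is replaced by polynomially many patches of the same weight, defined on squares of side $1/P$ in the new parameters. They satisfy
$$
|\partial_2X_i|,\ |\partial_1Y_i|\le P/\lambda_i,\qquad |\partial_1X_i|,\ |\partial_2Y_i|\ge1/P .
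$$
Take the squares so small that the twisting angles stay in the neighbourhood specified above.

Fix a sequence of these patches which occurs for an actual segment. A gate preserves $I$, so we write the parameters of the $i$th patch as $(t_{i-1},t_i)$. The passages are described by the equations
\begin{equation}\label{chain}
t_i=w\,\tau^{-1}\bigl(\varphi(X_{i+1}(t_i,t_{i+1}))-\varphi(Y_i(t_{i-1},t_i))\bigr),\qquad 0<i<m,
\end{equation}
where $\varphi$ is read in the coordinates of the corresponding gate. Each right-hand side lies in $[-w,w]$, depends on three variables, and has first and second derivatives at most $Pw$. Apply the contraction principle in the maximum norm. It gives a unique solution as a function of $(t_0,t_m)$, with first and second derivatives at most $Pw$, uniformly in $m$. Differentiating (\ref{chain}) and using induction on $i$, we get
$$
\Bigl|\frac{\partial t_i}{\partial t_m}\Bigr|\le\frac{Pw}{\lambda_{i+1}}\Bigl|\frac{\partial t_{i+1}}{\partial t_m}\Bigr|,\qquad 0<i<m,
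$$
and the symmetric estimate for the derivatives in $t_0$.

Consequently, for small $w$, the map $(t_0,t_m)\mapsto(X_1,Y_m)$ is, after rescaling, a $P$-patch of weight
$$
\lambda=\lambda_1\cdots\lambda_m\,w^{-(m-1)/2}.
$$
The linearization of (\ref{chain}) is the linearized orbit equation, so the tangent plane is the graph of the derivative along the segment. The size of the segment is at most $(P/w)^{m-1}\prod(P\lambda_i^3)\le P\lambda^3$. So the patch carries it. Summing over all sequences gives
$$
\sum\lambda^{-d}\le\sum_{m\ge2}P^mw^{d(m-1)/2}\le1
$$
when $w$ is a sufficiently small parameter. Restoring the removed pieces proves (H2) for large $A$.

\medskip
D) {\sl The estimate of the exponent.}

By Lemma \ref{thin} there is a polynomial $n_1\ge N$, independent of $h$, such that the points avoiding $H$ for $n_1$ steps have area at most $1/N$. Put $n=n_1^2$. We choose $h$, and hence $\eps$, so small that $n(h^2+\eps)\le1/N$.

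The union of $Z$, $B'$ and the supports of the gates has area at most $C(h^2+\eps)$. So, outside a set of area $C/N$, the first $n$ iterates of a point under $F_\flat$ avoid this union and visit $H$ during both the first and the last $n_1$ steps. Along such an orbit $G$ agrees with $F_\flat$. Between the two visits all returns are safe, so the derivative has norm at most $2$. Bound the remaining steps, and the exceptional points, by $\max\|DG\|$. This gives statement 3), and Proposition \ref{step} is proved.

\section{Proof of Theorem 1}

A) {\sl The first hole.}

Choose a finite piecewise smooth graph $\Gamma\subset\Sigma$ whose complement is an open disc. Identify this disc with an open square by an area-preserving diffeomorphism. Any two area-preserving embeddings of a closed disc in $\Sigma$ differ by a Hamiltonian diffeomorphism. We may therefore assume that $F$ is the identity on the central disc whose radius is one tenth of the half-side.

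After a small Hamiltonian perturbation away from this disc, $F(\Gamma)$ meets $\Gamma$ transversally in a finite set $E$ of smooth points. Compose $F$ with a small Hamiltonian map which slides along $F(\Gamma)$ near $E$. This keeps $E$ and moves $F^{-1}E$, so we can make these two sets disjoint. Call the resulting map $F_0$.

No three consecutive points of an $F_0$-orbit lie in $\Gamma$, and the same holds for a neighbourhood of $\Gamma$. Take two slightly smaller concentric squares with $\overline H_0\subset\Omega$, so that the complement of $H_0$ lies in this neighbourhood. Free segments then have bounded length. Thus $H_0$ is an $N_0$-hole for $F_0$ for every large $N_0$.

\medskip
B) {\sl The sequence of holes.}

Apply Proposition \ref{step} repeatedly, with parameter $r_k$ at step $k$. We obtain maps $F_{k+1}=S_kF_k$ and $N_k$-holes $H_k$, where $N_{k+1}=N_k^{A(r_k)}$. Choose $C_*=C_*(r)\ge3$ so that Lemma \ref{micro}c applies to blocks of side $1/T$ and cells of side at most $N^{1-C_*}$.

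Take $r_0=2$ and $N_0$ large. Let $r_{k+1}-r_k\in\{0,1\}$, and let $r_k$ tend to infinity so slowly that $N_k$ exceeds all the thresholds associated with the values $r\le r_k+3$. For given $r$, a bound $N_{k+1}^{o(1)}$ is also a bound $N_k^{o(1)}$. We may therefore assume that the numbers of letters and the normalized radii of their supports at level $k+1$ are at most $N_k^{1/2}$. In particular these letters are supported in the disc $\Delta_0$ of level $k$.

\medskip
C) {\sl Distributing the letters.}

We define affordable maps
$$
\widetilde S_k=Y_kM_kS_k
$$
together with words representing them. If the word for $\widetilde S_{k+1}$ is $g_0g_1\cdots g_m$, then $Y_kM_k$ is to act on the disc $\Delta_i$ of level $k$ by $\rho^{-i}g_i\rho^i$, and to be the identity elsewhere. The map $M_k$ comprises the copies of the mild letters, and $Y_k$ those of the tiny letters. The word for $\widetilde S_k$ consists of the single letter $Y_k$ followed by words for $M_k$ and $S_k$.

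We check that this definition is not circular. A fixed area-preserving change of coordinates, polar near the $\Delta_i$, puts their centres at the centres of a row of blocks of side $1/T$. So $M_k$ is affordable by Lemma \ref{micro}c. The bounds on its mild letters do not depend on the maps being copied. The mild letters of all the words therefore satisfy bounds fixed in advance. These bounds determine the length of each word, its mild letters and their positions. This defines every $M_k$, and hence all tiny letters other than the $Y_k$.

Finally, unfold the definition of $Y_k$. It consists of isometric copies of the tiny letters just defined, of all levels $j>k$, with pairwise disjoint supports. The copies of level $j$ are $1/N_j$-close to the identity in $C^{r_j}$. Since $r_j\to\infty$, the map $Y_k$ is a $C^\infty$ diffeomorphism, and it is tiny.

\medskip
D) {\sl The end of the proof.}

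Put $G_k=\widetilde S_kF_k=Y_kM_kF_{k+1}$. We claim that $G_k$ and $G_{k+1}$ are smoothly conjugate. Write $F'=F_{k+1}$. By statement 2) of the proposition, the discs $(F')^{-t}\Delta_0$, $0\le t\le mn_*$, are disjoint. For $1\le i\le m$ and $(i-1)n_*<t\le in_*$, put
$$
u=(F')^{-t}\,g_i\cdots g_m\,(F')^{t}\quad\mbox{on }(F')^{-t}\Delta_0,
$$
and put $u=\id$ elsewhere. Following an orbit through these discs gives $G_ku=uG_{k+1}$.

Hence $f=G_0$ satisfies $\Lambda(f)=\Lambda(G_{k+1})$ for every $k$. The map $\widetilde S_{k+1}$ is supported in $B_{k+1}$. Moreover $G_{k+1}=Y_{k+1}M_{k+1}F_{k+2}$, where $M_{k+1}$ consists of disjoint similar copies of mild maps. So $\log\max\|DG_{k+1}\|\le N_k^{o(1)}$, which is at most $N_k^{1/2}$ by the choice of thresholds. Statement 3) of the proposition gives
$$
\Lambda(f)\le C(r_k)N_k^{-1/2}\longrightarrow0 .
$$
Thus the Lyapunov exponents of $f$ vanish almost everywhere. Ruelle's inequality \cite{R} bounds the entropy of an invariant measure by the integral of the positive exponents, and this gives statement 3) of the theorem. The map $fF_0^{-1}$ is supported in a disc and is therefore Hamiltonian. Theorem 1 is proved.

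\section{Remarks and open problems}

Dimension two is used essentially in Section 5. A passage through a thin twist imposes one condition on an orbit and releases one parameter. On a surface this makes the surviving orbits hyperbolic, whereas in higher dimensions neutral directions remain.

\begin{problem}
Does Theorem 1 hold for volume-preserving diffeomorphisms in all dimensions? In particular, does it hold in an Anosov class on $T^3$?
\end{problem}

The construction makes constant use of cut-off functions, and we have not studied the ergodic components of $f$.

\begin{problem}
Can $f$ be chosen ergodic? Can it be chosen real-analytic in an Anosov or pseudo-Anosov class?
\end{problem}

Katok's companion question \cite[Problem 2]{BT2} concerns geodesic flows with zero Liouville entropy on surfaces of higher genus. A change of a Riemannian metric cannot be confined to a small region of phase space, so our argument does not apply to it.

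\end{document}
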